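\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Rd}{{\mathbb R^d}}
\newcommand{\LL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\1}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\bp}{{\bar p}}
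\newcommand{\bq}{{\bar q}}
\allowdisplaybreaks

\begin{document}
\title[Fractional SDEs with integrable drifts]{Fractional SDEs with integrable drifts: the critical case and a second threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For equations driven by a fractional Brownian motion with Hurst index $H<1/2$, scaling suggests that a drift in $L^q_tL^p_x$ gives a unique strong solution when $Hd/p+1/q\le 1-H$. We prove this, including the critical case of equality, under the additional condition $Hd(1/p-1/2)<1/2-H$, which is automatic for $p\ge2$. At the endpoint $q=\infty$ we assume continuity in time and obtain uniqueness in a natural class. When $d\ge2$ and the additional inequality is strictly reversed, we show that pathwise uniqueness fails, even for subcritical drifts. The main tool for well-posedness is the quantitative John--Nirenberg inequality for processes of vanishing mean oscillation.
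\end{abstract}
\maketitle

\section{Introduction}\label{sec.intro}
Let $B$ be a fractional Brownian motion in $\Rd$ with Hurst index $H$ and consider
\begin{equation}\label{eq.sde}
X_t=x+\int_0^tb(r,X_r)\,dr+B_t,\qquad t\in[0,1],
\end{equation}
where $b$ is a Borel vector field in $\LL^q_p:=L^q([0,1];L^p(\Rd))$. The scaling which preserves the law of $B$ does not increase the norm of $b$ at small scales exactly when
\begin{equation}\label{con.lps}
\frac{Hd}p+\frac1q\le1-H.
\end{equation}
For $H=1/2$ this is the Ladyzhenskaya--Prodi--Serrin condition. In that case Krylov and R\"ockner \cite{KR} proved strong well-posedness under strict inequality. The critical case of equality remained open for many years, until the works of Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM}, Krylov \cite{Kr}, and R\"ockner and Zhao \cite{RZ}. All of these use partial differential equations.

For $H<1/2$ no such equations are available. L\^e \cite{Le20} obtained strong well-posedness when $Hd/p+1/q<1/2-H$. Weak solutions exist whenever \eqref{con.lps} is strict, by Butkovsky, L\^e and Mytnik \cite{BLMy} and Butkovsky and Gallay \cite{BG}. Gu and Yu \cite{GY} construct strong solutions, and they record as an open problem whether the strict form of \eqref{con.lps} suffices for strong well-posedness. Very recently, Butkovsky, L\^e and Matsuda \cite{BLMa} proved strong existence, path-by-path uniqueness and stability under fractional counterparts of the Krylov--R\"ockner condition.

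We address two questions. Is \eqref{eq.sde} strongly well-posed on the critical line? Is \eqref{con.lps} the only restriction?

From now on $H\in(0,1/2)$. We work on a probability space with a filtration $(\cF_t)$ satisfying the usual conditions, and $\E_s$ is the conditional expectation given $\cF_s$. As in \cite{NO}, we assume that $B_t=\int_0^t\mathsf K_H(t,r)\,dW_r$, where $W$ is an $(\cF_t)$-Brownian motion and $\mathsf K_H$ is the usual Volterra kernel.

\begin{definition}\label{def.sol}
A \emph{solution} is a continuous adapted process $X$ such that, almost surely, $\int_0^1|b(r,X_r)|\,dr<\infty$ and \eqref{eq.sde} holds. It is \emph{strong} if it is adapted to the augmented filtration of $B$. It is a \emph{VMO solution} if
\begin{equation}\label{def.vmo}
\lim_{h\downarrow0}\ \sup_{0<t-s\le h}(t-s)^{-H}\Big\|\E_s\int_s^t|b(r,X_r)|\,dr\Big\|_\infty=0.
\end{equation}
\emph{Pathwise uniqueness} holds if any two solutions with the same $x$, $B$ and filtration coincide.
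\end{definition}

Our answers involve a second condition, which is not dictated by scaling:
\begin{equation}\label{con.second}
Hd\Big(\frac1p-\frac12\Big)<\frac12-H.
\end{equation}
Let $p\in[1,\infty)$ and $q\in[1,\infty]$. There are two main results.

\textbf{I.} \emph{Under \eqref{con.lps} and \eqref{con.second}, equation \eqref{eq.sde} has a strong solution from every starting point and pathwise uniqueness holds} (Theorem \ref{thm.lps}). Equality is allowed in \eqref{con.lps}. Uniqueness holds among all solutions, except at the endpoint $q=\infty$ of the critical line. There we assume $b\in C([0,1];L^p)$ and prove uniqueness among VMO solutions.

\textbf{II.} \emph{If $d\ge2$ and $Hd(1/p-1/2)>1/2-H$, then pathwise uniqueness fails for some $b\in\LL^\infty_p$} (Theorem \ref{thm.counter}). In particular, the strict form of \eqref{con.lps} does not imply strong well-posedness.

To our knowledge, the critical case in I and the result in II are new. Together they determine, for $d\ge2$, the finite exponents $p,q$ for which \eqref{eq.sde} is strongly well-posed, apart from the case of equality in \eqref{con.second} (Corollary \ref{cor.iff}). In the subcritical regime I overlaps with \cite{BLMa,GY}, and we claim no priority for the overlap.

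\begin{example}
Under \eqref{con.lps}, condition \eqref{con.second} holds as soon as $p>1/(1-H)$, or $Hd>1$, or $q\le2$.

(a) If $Hd>1$, then I applies to every time independent $b\in L^{Hd/(1-H)}(\Rd)$. This is the fractional analogue of the case $b\in L^d(\Rd)$, $d\ge3$, of \cite{Kr}.

(b) Let $d\ge2$. The class $\LL^\infty_1$ is subcritical for $H<1/(d+1)$. Strong well-posedness holds in this class for $H<1/(d+2)$ and fails for $H>1/(d+2)$.
\end{example}

The proof of I rests on the idea of L\^e \cite{Le22}: a uniform bound on \emph{conditional first moments} controls all moments, with constants proportional to the modulus of mean oscillation. On the critical line, the modulus in \eqref{def.vmo} is small but has no power decay. The John--Nirenberg inequality turns this smallness into the statement that the drift concentrates the law of $X_t$ by at most a factor close to $1$ per dyadic scale. The resulting loss is an arbitrarily small power, and \eqref{con.second} leaves room for it. A second use of the inequality bounds a dyadic energy of the drift, which takes the place of Girsanov's theorem. A third use gives all moments of the flow in the subcritical case.

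\textit{Further literature.} Comparing two solutions through a linear equation driven by $\int\nabla b(r,X_r)\,dr$ is the approach of Catellier and Gubinelli \cite{CG}; see also Galeati and Gerencs\'er \cite{GG}. Our telescoping over time lags is a form of the stochastic sewing of \cite{Le20}, shifted as in \cite{Ge}. Freezing the drift over a short final interval to study densities is familiar from \cite{DR}. Lemma \ref{lem.bv} is a variant of an estimate in \cite{BG}. The scheme behind II, a random drift which passes a separation from scale to scale by central limit fluctuations, is due to Hess-Childs and Rowan \cite{HR}, who work in H\"older--Besov spaces. What we add to it is a sparse drift, made of one tall bump at each time.

\textit{Open problems.} We do not treat equality in \eqref{con.second}, nor $d=1$ when \eqref{con.second} fails. The drift in II depends on time, and we do not know a time independent example. Path-by-path uniqueness on the critical line, and the removal of \eqref{def.vmo} at its endpoint, are also left open.

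Section \ref{sec.pert} contains estimates for perturbations of $B$. Section \ref{sec.sol} solves \eqref{eq.sde} for drifts in a Morrey class. Results I and II are proved in Section \ref{sec.app}. The appendix contains a lemma on linear equations and a classical anti-concentration bound.

\section{VMO perturbations}\label{sec.pert}
We use the following form of the John--Nirenberg inequality. It combines Proposition 2.2, Theorem 2.3 and Theorem 3.4 of \cite{Le22}.

\begin{theorem}[L\^e]\label{thm.jn}
Let $V$ be a real continuous adapted process on $[a,c]$ and let $\alpha\in(0,1]$. Suppose that $\|\E_s|V_t-V_s|\|_\infty\le K(t-s)^\alpha$ for $a\le s\le t\le c$. Then for every integer $m\ge1$ and every $\lambda>0$,
\begin{gather}
\big\|\E_a\sup_{t\in[a,c]}|V_t-V_a|^m\big\|_\infty\le m!\,\big(22K(c-a)^\alpha\big)^m,\label{jn.m}\\
\E\exp\big(\lambda\sup_{t\in[a,c]}|V_t-V_a|\big)\le2^{1+(44\lambda K)^{1/\alpha}(c-a)}.\label{jn.exp}
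\end{gather}
\end{theorem}

A \emph{perturbation} is a pair $(\psi,A)$ of continuous adapted processes such that $A_0=0$ and $|\psi_t-\psi_s|\le A(s,t):=A_t-A_s$ for $s\le t$. We write $A(J)=A(s,t)$ for $J=[s,t]$, and put
\[
X=B+\psi,\qquad \kappa_h(A)=\sup_{0<t-s\le h}(t-s)^{-H}\|\E_sA(s,t)\|_\infty.
\]
By \eqref{jn.m}, for every integer $m\ge1$,
\begin{equation}\label{est.Am}
\E_sA(s,t)^m\le C_m\,\kappa_h(A)^m(t-s)^{mH}\qquad\text{when }t-s\le h.
\end{equation}

In this section and the next we fix $\bp,\bq\in[1,2]$ such that
\begin{equation}\label{def.gamma}
2\gamma:=1-H-\frac1\bq-Hd\Big(\frac1\bp-\frac12\Big)>0,
\end{equation}
and we set $\nu=Hd(1/\bp-1/2)+\gamma$. Unless stated otherwise, the constants in $\les$ depend only on $d,H,\bp,\bq$. For $\phi$ on $\Rd$, $m\ge1$ and $R>0$, let
\[
\|\phi\|_{m,R}=\sup_{x\in\Rd}\Big(R^{-d}\int_{|y-x|<R}|\phi(y)|^m\,dy\Big)^{1/m}.
\]
Convolution with an integrable kernel is bounded for this norm, by the $L^1$ norm of the kernel. For $\rho\le R$ we have $\|\phi\|_{m,R}\les\|\phi\|_{m,\rho}\le(R/\rho)^{d/m}\|\phi\|_{m,R}$. For $f$ on $[0,1]\times\Rd$, with $f_r=f(r,\cdot)$, and an interval $I\subset[0,1]$, define
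\[
[f]_I=|I|^{1-H}\Big(\frac1{|I|}\int_I\|f_r\|_{\bp,|I|^H}^{\bq}\,dr\Big)^{1/\bq},\qquad
\|f\|_{(h)}=\sup_{|I|\le h}[f]_I.
\]

A \emph{block} is an interval $I=[s+h,s+2h]\subset[0,1]$ with $s\ge0$, $h>0$. Given a block, let $\delta_n=2^{-n}h$, let $\cD_n$ be the partition of $I$ into intervals of length $\delta_n$, and define the energies
\[
\cE_n(A)=\delta_n^{-2H}\Big\|\E_s\sum_{J\in\cD_n}A(J)^2\Big\|_\infty,\qquad n\ge0.
\]
For $J=[a,c]\in\cD_n$ we have $A(J)^2=2\int_JA(r,c)\,dA_r$. The optional projection of $r\mapsto A(r,c)$ is right continuous, hence bounded on $J$ by $\kappa_h(A)\delta_n^H$. Thus $\E_sA(J)^2\le2\kappa_h(A)\delta_n^H\E_sA(J)$, and summing over $J$ gives
\begin{equation}\label{est.apriori}
\cE_n(A)\le2\kappa_h(A)^2\,2^{nH}.
\end{equation}

\begin{theorem}\label{thm.block}
There is $\kappa_*=\kappa_*(d,H,\bp,\bq)\in(0,1]$ with the following property. Let $I=[s+h,s+2h]$ be a block and $(\psi,A)$ a perturbation with $\kappa:=\kappa_{2h}(A)\le\kappa_*$. Let $k\in\{0,1\}$ and let $f$ be a bounded Borel function such that $\nabla^kf$ is bounded and continuous in $x$. Then for every $m\ge0$ there are decompositions
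\[
\int_J\nabla^kf(r,X_r)\,dr=U_J+V_J,\qquad J\in\cD_m,
\]
linear in $f$, such that
\begin{align}
\E_s\sum_{J\in\cD_m}|U_J|^2&\les\big(\delta_m^{(1-k)H}2^{-m\gamma}[f]_I\big)^2,\label{est.U}\\
\E_s\sum_{J\in\cD_m}|V_J|&\les[f]_I\sum_{n\ge m}\delta_n^{(1-k)H}2^{-n\gamma}\big(\cE_n(A)^{1/2}+\kappa\big).\label{est.V}
\end{align}
\end{theorem}

To bound $\E_s\xi$ it is enough to bound $\E(\xi\,|\,\Gamma)$ for every $\Gamma\in\cF_s$ of positive probability. Conditioning on $\Gamma$ does not change $\E_u$ for $u\ge s$. In the proofs of this section and of Lemma \ref{lem.bv} we fix such a $\Gamma$, and $\E$ and $\|\cdot\|_2$ refer to $\PP(\cdot\,|\,\Gamma)$.

\begin{corollary}[Krylov estimate]\label{cor.krylov}
In the setting of Theorem \ref{thm.block}, every Borel $f$ satisfies
\begin{equation}\label{est.kryblock}
\E_s\int_I|f(r,X_r)|\,dr\les h^H[f]_I.
\end{equation}
Moreover, there is $C_1=C_1(d,H,\bp,\bq)$ such that, whenever $\kappa_{t-s}(A)\le\kappa_*$,
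\begin{equation}\label{est.krylov}
\E_s\int_s^t|f(r,X_r)|\,dr\le C_1(t-s)^H\|f\|_{(t-s)}.
\end{equation}
\end{corollary}
\begin{proof}
If $f$ is bounded and continuous in $x$, apply Theorem \ref{thm.block} to $|f|$ with $k=m=0$. The series in \eqref{est.V} converges by \eqref{est.apriori}, and \eqref{est.kryblock} follows. Since $[f]_I\le C(h)\|f\|_{L^2(I\times\Rd)}$, the measure $f\mapsto\E\int_If(r,X_r)\,dr$ is absolutely continuous. For general $f$, truncate $|f|$ and mollify it in $x$. Neither operation increases $[f]_I$, so Fatou's lemma gives \eqref{est.kryblock}. Summing over the blocks with $h=2^{-j}(t-s)$, $j\ge1$, gives \eqref{est.krylov}.
\end{proof}

\begin{remark}\label{rmk.extend}
By linearity and \eqref{est.kryblock}, the case $k=0$ of Theorem \ref{thm.block} extends to every $f$ which is a limit in $[\cdot]_I$ of bounded functions continuous in $x$.
\end{remark}

We prepare the proof of Theorem \ref{thm.block} with two results. For $u<t$, the vector $B_t-\E_uB_t$ is independent of $\cF_u$ and Gaussian, with covariance $\sigma^2(u,t)$ times the identity. By local nondeterminism,
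\[
c_H(t-u)^{2H}\le\sigma^2(u,t)\le(t-u)^{2H}.
\]
Let $P_{u,t}$ be the convolution with the law of this vector, and let
\[
X^u_t=\E_uB_t+\psi_u,\qquad w_\rho(x)=\rho^{-d}(1+|x|/\rho)^{-d-1}.
\]
We will use the elementary bounds
\begin{equation}\label{est.w}
w_\rho(x+y)\le(1+|y|/\rho)^{d+1}w_\rho(x),\qquad \sup_x\,(w_\rho*|\phi|)(x)\les\|\phi\|_{1,\rho}.
\end{equation}

\begin{lemma}\label{lem.step}
Let $u<t$, $v=(u+t)/2$, $\rho=(t-u)^H$, $k\in\{0,1\}$ and $\|\phi\|_{1,\rho}<\infty$. Put $G=\E_vB_t-\E_uB_t$ and
\begin{align*}
N&=\nabla^kP_{v,t}\phi(X^u_t+G)-\nabla^kP_{u,t}\phi(X^u_t),&\Pi&=(w_\rho*|\phi|)(X^u_t),\\
D&=\nabla^kP_{v,t}\phi(X^v_t)-\nabla^kP_{v,t}\phi(X^u_t+G),&\Theta&=\big(1+\rho^{-1}|G|+\rho^{-1}A(u,t)\big)^{d+1}.
\end{align*}
Then $N$ is $\cF_v$-measurable, $\E_uN=0$, and
\[
|\nabla^kP_{u,t}\phi(X^u_t)|+|N|\les\rho^{-k}\Theta\Pi,\qquad|D|\les\rho^{-k-1}A(u,t)\,\Theta\Pi.
\]
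If $\kappa_{t-u}(A)\le1$, then $\E_u\Theta^2\les1$.
\end{lemma}
\begin{proof}
The vector $G$ is independent of $\cF_u$ and Gaussian with variance $\sigma^2(u,t)-\sigma^2(v,t)\le\rho^2$ in each coordinate. This gives $\E_uN=0$. For $j\le2$, the $j$-th derivatives of the kernels of $P_{u,t}$ and $P_{v,t}$ are bounded by $C\rho^{-j}w_\rho$. Since $X^v_t=X^u_t+G+\psi_v-\psi_u$, the pointwise bounds follow from \eqref{est.w} and the mean value theorem. The last claim follows from \eqref{est.Am}.
\end{proof}

\begin{proposition}\label{prop.density}
There is $\kappa_*\in(0,1]$ such that if $s\le u<t$ and $\kappa_{t-s}(A)\le\kappa_*$, then the variable $\Pi$ of Lemma \ref{lem.step} satisfies
\[
(\E_s\Pi^2)^{1/2}\les\Big(\frac{t-s}{t-u}\Big)^{\nu}\|\phi\|_{\bp,(t-s)^H}.
\]
\end{proposition}
\begin{proof}
Put $R=(t-s)^H$ and $\kappa=\kappa_{t-s}(A)\le1$. For $u\in[s,t)$, let $T(u)$ be the least constant such that
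\[
\E P_{u,t}g(X^u_t)\le T(u)\|g\|_{1,R}\qquad\text{for all }g\ge0.
\]
By \eqref{est.w}, $T(u)$ is finite, and $T(u)\les1$ if $u\le(s+t)/2$. With $\rho=(t-u)^H$, \eqref{est.w} also gives $w_\rho*g\les P_{u,t}(w_\rho*g)$. Therefore
\begin{equation}\label{tmp.T}
\E(w_\rho*g)(X^u_t)\les T(u)\|g\|_{1,R}.
\end{equation}
Apply Lemma \ref{lem.step} to $g$ with $k=0$. By \eqref{est.Am} and the Cauchy--Schwarz inequality, $\E_u|D|\les\kappa\,(w_\rho*g)(X^u_t)$. Together with $\E N=0$ and \eqref{tmp.T}, this yields
\[
T\big((u+t)/2\big)\le(1+C\kappa)\,T(u),\qquad C=C(d,H).
\]
Choose $\kappa_*\le1$ with $1+C\kappa_*\le2^\gamma$. Every $u\in[s,t)$ satisfies $t-u=2^{-n}(t-u_0)$ for some $n\ge0$ and $u_0\in[s,(s+t)/2]$. Hence $T(u)\les2^{n\gamma}\le((t-s)/(t-u))^\gamma$.

By Jensen's inequality, $\Pi^\bp\les(w_\rho*|\phi|^\bp)(X^u_t)$. It follows from \eqref{est.w} and \eqref{tmp.T} that
\[
\Pi\les(R/\rho)^{d/\bp}\|\phi\|_{\bp,R}\qquad\text{and}\qquad\E\Pi^\bp\les T(u)\|\phi\|_{\bp,R}^\bp.
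\]
Writing $\Pi^2=\Pi^{2-\bp}\Pi^\bp$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm.block}]
For $r\in I$ and $n\ge0$ we have $r-\delta_n\ge s$. Define
\begin{equation}\label{def.Fn}
F^n_r=\nabla^kP_{r-\delta_n,r}f_r(X^{r-\delta_n}_r).
\end{equation}
By bounded convergence, $F^n_r\to\nabla^kf(r,X_r)$ in $L^1(I\times\Omega)$. Lemma \ref{lem.step}, with $u=r-\delta_n$ and $t=r$, gives $F^{n+1}_r-F^n_r=N^n_r+D^n_r$. Put $\varphi_r=\|f_r\|_{\bp,h^H}$. Since $\Pi$ is $\cF_u$-measurable, $\|\Theta\Pi\|_2\les\|\Pi\|_2$, and Proposition \ref{prop.density} shows that
\begin{gather}
\|F^n_r\|_2+\|N^n_r\|_2\les\delta_n^{-kH}2^{n\nu}\varphi_r,\label{tmp.N}\\
\E|D^n_r|\les\delta_n^{-kH}2^{n\nu}\varphi_r\cdot\delta_n^{-H}\|A(r-\delta_n,r)\|_2.\label{tmp.D}
\end{gather}
Since $\bq\le2$ and $1-1/\bq-\nu=H+\gamma$, H\"older's inequality gives
\begin{equation}\label{tmp.phi}
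2^{n\nu}\Big(\sum_{J\in\cD_n}\Big(\int_J\varphi_r\,dr\Big)^2\Big)^{1/2}\le2^{n\nu}\delta_n^{1-1/\bq}\|\varphi\|_{L^\bq(I)}=\delta_n^H2^{-n\gamma}[f]_I.
\end{equation}
Write $a_n=\delta_n^{(1-k)H}2^{-n\gamma}[f]_I$. From \eqref{tmp.N} and \eqref{tmp.phi},
\[
\sum_{J\in\cD_m}\E\Big|\int_JF^m_r\,dr\Big|^2\les a_m^2.
\]
The variable $N^n_r$ is $\cF_r$-measurable and $\E_{r-\delta_n}N^n_r=0$. So $N^n_r$ and $N^n_{r'}$ are orthogonal when $|r-r'|\ge\delta_n$, and for $n\ge m$,
\[
\sum_{J\in\cD_m}\E\Big|\int_JN^n_r\,dr\Big|^2\le3\sum_{J\in\cD_n}\Big(\int_J\|N^n_r\|_2\,dr\Big)^2\les a_n^2.
\]
As $a_n$ decays geometrically, $U_J:=\int_JF^m_r\,dr+\sum_{n\ge m}\int_JN^n_r\,dr$ satisfies \eqref{est.U}.

The remainder is $V_J=\sum_{n\ge m}\int_JD^n_r\,dr$. For $r\in J\in\cD_n$ we have $A(r-\delta_n,r)\le A(J)+A(J-\delta_n)$. All intervals $J-\delta_n$ belong to $\cD_n$ except one, which lies in $[s,s+h]$ and is estimated by \eqref{est.Am}. Hence \eqref{tmp.D}, \eqref{tmp.phi} and the Cauchy--Schwarz inequality give
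\[
\E\int_I|D^n_r|\,dr\les a_n\big(\cE_n(A)^{1/2}+\kappa\big).
\]
This proves \eqref{est.V}.
\end{proof}

\section{VMO solutions}\label{sec.sol}
Let $\cS$ be the set of bounded Borel vector fields which are $C^1$ in $x$ with bounded gradient. Let $\cM$ be the set of Borel vector fields which are limits of elements of $\cS$ in the norm $\|\cdot\|_{(1)}$. Bounded $f$ satisfy $\|f\|_{(h)}\les h^{1-H}\sup|f|$. Hence $\|b\|_{(h)}\to0$ as $h\downarrow0$ for each $b\in\cM$, and the convergence is uniform along convergent sequences in $\cM$.

\begin{theorem}\label{thm.morrey}
Assume \eqref{def.gamma}. For every $b\in\cM$ and $x\in\Rd$, equation \eqref{eq.sde} has a strong VMO solution, and any two VMO solutions coincide.
\end{theorem}

For the next four results we fix a set $\cK\subset\cM$ and a non-decreasing function $\omega$ such that
\[
\sup_{b\in\cK}\|b\|_{(h)}\le\omega(h),\qquad\lim_{h\downarrow0}\omega(h)=0.
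\]
We choose $h_0=2^{-n_0}\le1$ with $\omega(h_0)\le1$ and $C_1\omega(h_0)\le\kappa_*/2$. To a solution $X$ with drift $b$ we attach the perturbation $\psi=X-B$, $A_t=\int_0^t|b(r,X_r)|\,dr$.

\begin{lemma}\label{lem.kappa}
A VMO solution with drift $b\in\cK$ satisfies $\kappa_h(A)\le C_1\omega(h)$ for all $h\le h_0$.
\end{lemma}
\begin{proof}
By \eqref{est.krylov}, the claim holds for every $h\le h_0$ with $\kappa_h(A)\le\kappa_*$. By \eqref{def.vmo} this covers all small $h$. If the claim holds for $h\le h_0/2$, then $\kappa_{2h}(A)\le2\kappa_h(A)\le\kappa_*$, so it holds for $2h$.
\end{proof}

For solutions, the growth in \eqref{est.apriori} can be removed.

\begin{proposition}\label{prop.energy}
Let $X$ be a VMO solution with drift $b\in\cK$. On every block with $2h\le h_0$,
\[
\sup_{m\ge0}\cE_m(A)\les\omega(2h)^2.
\]
\end{proposition}
\begin{proof}
Put $\eta=\omega(2h)$ and $\cE_m=\cE_m(A)$. Then $[b]_I\le\eta$, and $\kappa=\kappa_{2h}(A)\les\eta$ by Lemma \ref{lem.kappa}. By Remark \ref{rmk.extend} we may apply Theorem \ref{thm.block} with $k=0$ and $f=|b|$. Thus $A(J)=U_J+V_J$ for $J\in\cD_m$. Either $A(J)\le2|U_J|$ or $A(J)\le2|V_J|$. With $\lambda=\delta_m^H2^{m\gamma}$ we therefore have
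\[
A(J)^2\le4|U_J|^2+2\lambda|V_J|+A(J)^2\1_{(A(J)>\lambda)}.
\]
Fix an integer $l\ge2+1/\gamma$. The John--Nirenberg bound \eqref{est.Am} gives
\[
\delta_m^{-2H}\sum_{J\in\cD_m}\E_sA(J)^2\1_{(A(J)>\lambda)}\les2^m2^{-m\gamma(l-2)}\kappa^l\les\eta^2.
\]
Combining this with \eqref{est.U} and \eqref{est.V}, we obtain
\begin{equation}\label{tmp.rec}
\cE_m\les\eta^2+\eta\sum_{n\ge m}2^{-(n-m)(H+\gamma)}\cE_n^{1/2}\qquad\text{for all }m\ge0.
\end{equation}
Now fix $m$ and let $S=\sup_{n\ge m}2^{-(n-m)H}\cE_n$, which is finite by \eqref{est.apriori}. For $j\ge m$, \eqref{tmp.rec} at level $j$ gives $\cE_j\les\eta^2+\eta\,2^{(j-m)H/2}S^{1/2}$. Hence $S\les\eta^2+\eta S^{1/2}$, and so $\cE_m\le S\les\eta^2$.
\end{proof}

Let $X,X'$ be VMO solutions driven by the same $B$, with starting points $x,x'$ and drifts $b,b'\in\cK$. Let $(\psi,A)$ and $(\psi',A')$ be their perturbations. For $f\in\cK\cap\cS$, define the Lipschitz matrix valued process
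\[
M_t=\int_0^t\int_0^1\nabla f\big(r,\vartheta X_r+(1-\vartheta)X'_r\big)\,d\vartheta\,dr.
\]
Let $\Phi_{u,t}$ solve $\partial_t\Phi_{u,t}=\dot M_t\Phi_{u,t}$, $\Phi_{u,u}=\mathrm{Id}$. With $|\cdot|$ the operator norm, put
\begin{equation}\label{def.L}
L_{s,t}=\sup_{u,v\in[s,t]}\log|\Phi_{u,v}|.
\end{equation}
Both orders of $u$ and $v$ are allowed. The function $L$ is non-negative and continuous, and $L_{s,t}\le L_{s,u}+L_{u,t}$ for $s\le u\le t$.

\begin{proposition}\label{prop.L}
On every block with $2h\le h_0$ we have $\E_sL_{s+h,s+2h}\les\omega(2h)$.
\end{proposition}
\begin{proof}
Put $\eta=\omega(2h)\le1$. For each $\vartheta\in[0,1]$, the pair $(\vartheta\psi+(1-\vartheta)\psi',A+A')$ is a perturbation. Lemma \ref{lem.kappa} gives $\kappa_{2h}(A+A')\le2C_1\eta\le\kappa_*$, and Proposition \ref{prop.energy} gives $\cE_n(A+A')\les\eta^2$.

The function $\Psi(z)=\inf_{z=z_1+z_2}(|z_1|^2+|z_2|)$ is convex, and $|z|^2\wedge1\le4\Psi(z)$. Let $M_J$ be the increment of $M$ over $J$. Jensen's inequality in $\vartheta$ and Theorem \ref{thm.block} with $k=1$ yield
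\[
\E_s\sum_{J\in\cD_m}\big(|M_J|^2\wedge1\big)\les\eta^22^{-m\gamma}.
\]
So $Q=\sum_{m\ge0}2^{m\gamma/2}\sum_{J\in\cD_m}(|M_J|^2\wedge1)$ satisfies $\E_sQ\les\eta^2$. By Lemma \ref{lem.linear} with $\alpha=\gamma/4$, we have $L_{s+h,s+2h}\les Q^{1/2}+Q$, and the result follows.
\end{proof}

These bounds need not be summable over the blocks $[2^{-j-1},2^{-j}]$. They do show that the amplification over $[2^{-n},1]$ is $e^{o(n)}$, whereas two solutions from the same point are only of order $2^{-nH}$ apart at time $2^{-n}$.

\begin{proposition}\label{prop.stab}
There are a constant $C$ and a sequence $\varepsilon_n\to0$, depending only on $\omega,d,H,\bp,\bq$, such that for $n>n_0$,
\[
\PP\Big(\sup_{t\le1}|X_t-X'_t|>2^{-nH/3}\Big)\le\varepsilon_n+C2^{nH}\big(|x-x'|+\|b-f\|_{(1)}+\|b'-f\|_{(1)}\big).
\]
\end{proposition}
\begin{proof}
The difference $Z=X-X'$ satisfies
\[
\dot Z_t=\dot M_tZ_t+g_t,\qquad g_t=(b-f)(t,X_t)-(b'-f)(t,X'_t).
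\]
Variation of constants on $[2^{-n},1]$ gives $\sup_{t\le1}|Z_t|\le\exp(L_{2^{-n},1})\,\Xi$, where
\[
\Xi=|x-x'|+(A+A')(0,2^{-n})+\int_0^1|g_r|\,dr.
\]
By Lemma \ref{lem.kappa}, and by \eqref{est.krylov} on intervals of length $h_0$,
\[
\E\Xi\le|x-x'|+2^{-nH}+C\big(\|b-f\|_{(1)}+\|b'-f\|_{(1)}\big).
\]
The interval $[2^{-n},1]$ is covered by the blocks $[2^{-j-1},2^{-j}]$, $n_0\le j<n$, and by at most $2/h_0$ blocks of length $h_0/2$. Hence Proposition \ref{prop.L} gives
\[
\E L_{2^{-n},1}\le C+C\sum_{j=n_0}^{n-1}\omega(2^{-j})=o(n).
\]
The probability in the statement is at most $\PP(L_{2^{-n},1}>\frac13nH\log2)+\PP(\Xi>2^{-2nH/3})$. We conclude by Markov's inequality.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm.morrey}]
Choose $b^j\in\cS$ with $\|b^j-b\|_{(1)}\to0$ and let $\cK=\{b,b^1,b^2,\dots\}$. For uniqueness, apply Proposition \ref{prop.stab} with $x'=x$, $b'=b$ and $f=b^j$. Then let $j\to\infty$, and afterwards $n\to\infty$.

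For existence, let $X^j$ be the solution with drift $b^j$, given by Picard iteration. It is strong, and it is a VMO solution because $b^j$ is bounded. Proposition \ref{prop.stab}, applied to $X^i,X^j$ and $f=b^j$, shows that $(X^j)$ is Cauchy in probability for the uniform norm. Along a subsequence it converges almost surely to a continuous process $X$ adapted to the augmented filtration of $B$.

Let $A_t$ be the variation of $X-B$ on $[0,t]$. Lower semicontinuity of the variation, Fatou's lemma and Lemma \ref{lem.kappa} show that $A$ is finite and that $\kappa_h(A)\le C_1\omega(h)$ for $h\le h_0$. So \eqref{est.krylov} applies to $X$ as well as to each $X^j$. For every $i$,
\begin{multline*}
\E\int_0^1|b^j(r,X^j_r)-b(r,X_r)|\,dr\\
\le C\|b^j-b^i\|_{(1)}+C\|b^i-b\|_{(1)}+\E\int_0^1|b^i(r,X^j_r)-b^i(r,X_r)|\,dr.
\end{multline*}
Letting $j\to\infty$ and then $i\to\infty$, we see that $X$ solves \eqref{eq.sde}. Consequently $A_t=\int_0^t|b(r,X_r)|\,dr$, and \eqref{def.vmo} holds.
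\end{proof}

\section{Applications}\label{sec.app}
\subsection{Integrable drifts up to the critical line}
\begin{theorem}\label{thm.lps}
Let $H\in(0,1/2)$, $d\ge1$, $p\in[1,\infty)$ and $q\in[1,\infty]$ satisfy \eqref{con.lps} and \eqref{con.second}. Let $b\in\LL^q_p$ and $x\in\Rd$.

\textup{(a)} If $Hd/p<1-H$, which is the case whenever $q<\infty$, then \eqref{eq.sde} has a strong solution and pathwise uniqueness holds.

\textup{(b)} If $Hd/p=1-H$ and $b\in C([0,1];L^p(\Rd))$, then \eqref{eq.sde} has a strong VMO solution, and any two VMO solutions coincide.
\end{theorem}

To remove the condition \eqref{def.vmo} in part (a), we need a Krylov estimate which assumes nothing about $\kappa_h(A)$. In this subsection the constants may also depend on $p$ and $q$.

\begin{lemma}\label{lem.bv}
Let $p,q\in[1,\infty)$ satisfy $Hd/p+1/q=1-H$, and let $(\psi,A)$ be a perturbation with $A_1$ bounded. Then for all Borel $f\ge0$ and $s<t$,
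\[
\E_s\int_s^tf(r,X_r)\,dr\les\|f\|_{L^q([s,t];L^p)}\big((t-s)^H+\E_sA(s,t)\big).
\]
\end{lemma}
\begin{proof}
Write $\|f\|$ for the norm on the right. First let $f$ be continuous with compact support. On a block $I=[s+h,s+2h]\subset[s,t]$, take $F^n_r$ from \eqref{def.Fn} with $k=0$, and write $F^{n+1}_r-F^n_r=N^n_r+D^n_r$ as before. We have $\E N^n_r=0$. The heat kernel bounds $\sup|\nabla^jP_{u,r}\phi|\les(r-u)^{-jH-Hd/p}\|\phi\|_{L^p}$, $j=0,1$, give $\int_IF^0_r\,dr\les h^H\|f\|$ and
\[
|D^n_r|\les\delta_n^{-Hd/p}\|f_r\|_{L^p}\min\big(1,\delta_n^{-H}A(r-\delta_n,r)\big).
\]
We use $\min(1,z)\le z^{1-1/q}$, H\"older's inequality on $I\times\Omega$, and $\int_IA(r-\delta_n,r)\,dr\le\delta_nA(s,t)$. Since $(1-H)(1-1/q)-Hd/p=H/q$, the result is
\[
\E\int_I|D^n_r|\,dr\les\delta_n^{H/q}\|f\|\,\big(\E A(s,t)\big)^{1-1/q}.
\]
Sum over $n\ge0$ and over $h=2^{-j}(t-s)$, $j\ge1$, and apply Young's inequality. This proves the claim for such $f$. It also shows that the measure $f\mapsto\E\int_s^tf(r,X_r)\,dr$ is absolutely continuous. The general case follows by density and Fatou's lemma.
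\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm.lps}]
After decreasing $q$, we may assume equality in \eqref{con.lps}. Then $q<\infty$ in case (a) and $q=\infty$ in case (b). Take $\bp=p\wedge2$ and $\bq=q\wedge2$. If $q\ge2$, then
\[
2\gamma=\frac12-H-Hd\Big(\frac1p-\frac12\Big)_+,
\]
which is positive by \eqref{con.second} and $H<1/2$. If $q<2$, then $2\gamma=Hd/(p\vee2)>0$. So \eqref{def.gamma} holds.

By H\"older's inequality, for every $q_1\in[\bq,\infty]$,
\begin{equation}\label{est.embed}
[f]_I\les|I|^{1-H-Hd/p-1/q_1}\|f\|_{L^{q_1}(I;L^p)}.
\end{equation}
In particular $\|f\|_{(1)}\les\|f\|_{\LL^q_p}$. In both cases, truncation and spatial mollification give $b^j\in\cS$ with $b^j\to b$ in $\LL^q_p$. (In case (b) we use that $\{b_t:t\in[0,1]\}$ is compact in $L^p$.) Thus $b\in\cM$. Theorem \ref{thm.morrey} proves (b) and the existence claim in (a).

It remains to show that in case (a) every solution $X$ satisfies \eqref{def.vmo}. Let $(\psi,A)$ be its perturbation, and let $(\psi^N,A^N)$ be this pair stopped when $A$ reaches $N$. Then $A^N(s,t)\le\int_s^t|b(r,B_r+\psi^N_r)|\,dr$. By Lemma \ref{lem.bv},
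\[
\E_sA^N(s,t)\le C\|b\|_{L^q([s,t];L^p)}\big((t-s)^H+\E_sA^N(s,t)\big).
\]
As $q<\infty$, the norm on the right tends to $0$ uniformly as $t-s\to0$. For small $t-s$ we absorb the last term and let $N\to\infty$. This gives $\E_sA(s,t)\le2C\|b\|_{L^q([s,t];L^p)}(t-s)^H$, which implies \eqref{def.vmo}.
\end{proof}

\subsection{Moments of the flow}
Below the critical line, the logarithm of the distance between two solutions is itself a VMO process.

\begin{theorem}\label{thm.flow}
In the setting of Theorem \ref{thm.lps}, suppose that $\theta:=1-H-Hd/p-1/q>0$. Let $X^x$ be the solution starting from $x$. There is $C=C(d,H,p,q,\|b\|_{\LL^q_p})$ such that for all $x\ne y$ and all $m\in\R$,
\[
\E\sup_{t\le1}\Big(\frac{|X^x_t-X^y_t|}{|x-y|}\Big)^m\le2\exp\big(C|m|^{1/\theta}\big).
\]
\end{theorem}
\begin{proof}
Take $\bp,\bq$ and $b^j$ as in the previous proof, so that $\|b^j_t\|_{L^p}\le\|b_t\|_{L^p}$. By \eqref{est.embed} we may use $\omega(h)=Ch^\theta$ in Section \ref{sec.sol}. Let $Z^j$ be the difference of the solutions with drift $b^j$ starting from $x$ and $y$. With $f=b^j$ we have $Z^j_t=\Phi_{s,t}Z^j_s$. Hence $V=\log|Z^j|$ is continuous and adapted, and $|V_t-V_s|\le L_{s,t}$.

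For $t-s\le h_0$, summing Proposition \ref{prop.L} over $h=2^{-i}(t-s)$, $i\ge1$, gives $\E_s|V_t-V_s|\le C(t-s)^\theta$, uniformly in $j$. By subdivision the same holds for all $s\le t$. Now \eqref{jn.exp} gives the claim for $b^j$. The approximating solutions converge uniformly in probability, by the proof of Theorem \ref{thm.morrey}, so Fatou's lemma gives the claim for $b$.
\end{proof}

\subsection{Sharpness}
We first recall why \eqref{con.lps} is necessary. The example is of the kind given in \cite{GG}.

\begin{proposition}\label{prop.super}
If $Hd/p+1/q>1-H$, then pathwise uniqueness fails for $x=0$ and some $b\in\LL^q_p$.
\end{proposition}
\begin{proof}
Choose $a\in(0,H)$ with $ad/p+1/q>1-a$. Let $\chi\in C_c^\infty(\Rd;\Rd)$ equal $\pm e_1$ on the ball of radius $1/2$ around $\pm e_1$. Put $b(t,y)=at^{a-1}\chi(y/t^a)$. Then $\|b_t\|_{L^p}=Ct^{a-1+ad/p}$, so $b\in\LL^q_p$. The stopping time $\inf\{t>0:|B_t|\ge t^a/2\}$ is almost surely positive. Up to this time both $B_t+t^ae_1$ and $B_t-t^ae_1$ solve \eqref{eq.sde}. Both extend to $[0,1]$, since $b$ is bounded and Lipschitz away from $t=0$.
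\end{proof}

\begin{theorem}\label{thm.counter}
Let $H\in(0,1/2)$, $d\ge2$ and $p\ge1$ satisfy $Hd(1/p-1/2)>1/2-H$. Then pathwise uniqueness fails for $x=0$ and some $b\in\LL^\infty_p$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop.super} we may assume that $Hd/p\le1-H$. The hypothesis says that $1/H+d-2d/p<2$. Choose $a\in(0,H)$ and $\beta'\in(0,1)$ such that
\[
\beta:=\frac12\Big(\frac1a+d-\frac{2d}p\Big)<\beta'.
\]
Put $r_k=\exp(-(\beta')^{-k})$, so that $r_{k-1}=r_k^{\beta'}$. Let $k_0$ be a large integer and $T=2^{-k_0}$. In this proof the constants in $\les$ do not depend on $k_0$, $k$ or $n$.

\textit{Step 1. A random drift.} For $k\ge k_0$, call $[2^{-k-1},2^{-k})$ the $k$-th \emph{stage}. Thus stage $k$ is followed by stage $k-1$. Divide stage $k$ into $n_k=\lceil2^{-k-1}r_k^{-1/a}\rceil$ \emph{steps} of equal length $\tau_k$. For $k_0$ large, $r_k^{1/a}/2\le\tau_k\le r_k^{1/a}$. Put $\ell_k=r_k^{-d/p}\tau_k$. Since $1/a>1+d/p$, we have
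\begin{equation}\label{tmp.ell}
\ell_k\le r_k,\qquad\ell_k^2\,n_k\,r_k^d\gtrsim2^{-k}r_k^{2\beta}.
\end{equation}
Let $e(k)=e_1$ for odd $k$ and $e(k)=e_2$ for even $k$. Fix a smooth $\chi:\Rd\to[0,1]$ with $\chi(y)=1$ for $|y|\le3$ and $\chi(y)=0$ for $|y|\ge4$. Let $\xi=(\xi_{k,j})$ be independent uniform points of $[-2,2]^d$, independent of $W$. On the $j$-th step of stage $k$, set
\[
b(t,y)=r_k^{-d/p}\,\chi\Big(\frac{y-\xi_{k,j}}{r_k}\Big)\,e(k).
\]
Set $b=0$ at all other times. For every value of $\xi$ we have $\|b_t\|_{L^p}\le\|\chi\|_{L^p}$. Also, $b$ is bounded and Lipschitz in $y$ on $[t_0,1]$ for each $t_0>0$.

For $n\ge k_0$, let $X^n=B$ and $Y^n=B+10r_ne(n+1)$ on $[0,2^{-n-1}]$. After that time let both solve $dX=b(t,X)\,dt+dB$. Put $Z^n=X^n-Y^n$ and
\[
\Lambda_n=\int_{2^{-n-1}}^1t^{-1/2}\big(|b(t,X^n_t)|+|b(t,Y^n_t)|\big)\,dt.
\]

\textit{Step 2. The drift is integrable along the paths.} Consider the $j$-th step of a stage $k\le n$. Let $O$ be the oscillation of $B$ on this step and $y$ the position of $X^n$ at its start. The pair $(O,y)$ is independent of $\xi_{k,j}$. The path meets the bump during the step only if $|\xi_{k,j}-y|\le4r_k+O$. Since $\E O^d\les\tau_k^{Hd}\le r_k^d$, we get
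\[
\E|b(t,X^n_t)|\les r_k^{d-d/p}\le1.
\]
The same holds for $Y^n$. Hence $\E\Lambda_n\les T^{1/2}$.

Let $\Omega_0$ be the event that $|B_t-B_s|\le|t-s|^a$ for all $s,t\in[0,T]$. Let $\Omega_n$ be the event that $X^n$ and $Y^n$ stay in the unit ball on $[0,T]$. From $a<H$ and the bound on $\Lambda_n$, we see that $\PP(\Omega_0\cap\Omega_n)\to1$ as $k_0\to\infty$, uniformly in $n\ge k_0$.

\textit{Step 3. Each stage increases the separation.} Define
\[
S_k=\big\{|Z^n_{2^{-k}}\cdot e(k)|\ge10r_{k-1}\big\}.
\]
The event $S_{n+1}$ holds by construction. We claim that for $k_0\le k\le n$,
\begin{equation}\label{tmp.stage}
\PP\big((\Omega_0\cap\Omega_n\cap S_{k+1})\setminus S_k\big)\les2^{k/2}r_k^{\beta'-\beta}.
\end{equation}
Condition on the whole path of $B$ and on the points $\xi_{k',j}$ with $k'>k$, and suppose that $\Omega_0\cap S_{k+1}$ occurs. During stage $k$ the drift is parallel to $e(k)$, so $Z^n\cdot e(k+1)$ is constant. Hence $|Z^n|\ge10r_k$ throughout this stage.

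By translation invariance, a solution which starts the $j$-th step at $y$ receives from the drift a displacement $u_j(\xi_{k,j}-y)\,e(k)$ during that step, where the function $u_j$ depends only on $B$. On $\Omega_0$ the oscillation of $B$ during the step is at most $r_k$, and the drift moves the solution by at most $\ell_k\le r_k$. Therefore
\[
u_j(z)=0\ \text{ if }|z|\ge5r_k,\qquad u_j(z)=\ell_k\ \text{ if }|z|\le r_k.
\]
Let $y,y'$ be the positions of $X^n,Y^n$ at the start of the step. The increment of $Z^n\cdot e(k)$ over the step is
\[
\zeta_j=u_j(\xi_{k,j}-y)-u_j(\xi_{k,j}-y').
\]
If $|y|,|y'|\le1$, the open balls of radius $5r_k$ around $y$ and $y'$ are disjoint and lie in $[-2,2]^d$. In that case the conditional law of $\zeta_j$ given the earlier steps is a measure $\mu_j$ which does not depend on $y,y'$. It gives mass at least $cr_k^d$ to each of the points $\ell_k$ and $-\ell_k$.

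If $y$ or $y'$ lies outside the unit ball, replace $\zeta_j$ by an auxiliary independent variable with law $\mu_j$. The modified variables are independent with laws $\mu_j$, and they agree with the original ones on $\Omega_n$. An interval of length $\ell_k$ misses one of the points $\pm\ell_k$. By Lemma \ref{lem.rogozin} and \eqref{tmp.ell}, the sum of the modified variables falls in a given interval of length $20r_{k-1}$ with probability at most
\[
C\,\frac{r_{k-1}}{\ell_k(n_kr_k^d)^{1/2}}\les2^{k/2}r_k^{\beta'-\beta}.
\]
The value of $Z^n$ at the start of the stage is fixed by the conditioning, so this proves \eqref{tmp.stage}.

\textit{Step 4. A deterministic drift.} The right side of \eqref{tmp.stage} is summable in $k$. Put $\varrho=10r_{k_0-1}$. By Steps 2 and 3 we can fix $k_0$ such that, for all $n\ge k_0$,
\[
\PP(|Z^n_T|\ge\varrho)-\E\Lambda_n\ge3/4.
\]
The variables $\Upsilon_n=\PP(|Z^n_T|\ge\varrho\,|\,\xi)-\E(\Lambda_n\,|\,\xi)$ are bounded above by $1$. By Fatou's lemma, $\E\limsup_n\Upsilon_n\ge3/4$. We fix a value of $\xi$ for which $\Upsilon_n\ge1/2$ for infinitely many $n$. The drift $b$ is now deterministic, and along a subsequence
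\begin{equation}\label{tmp.fixed}
\PP(|Z^n_T|\ge\varrho)\ge1/2,\qquad\E\Lambda_n\le1/2.
\end{equation}

\textit{Step 5. Passage to the limit.} On $[0,t_0]$ the variations of $X^n-B$ and $Y^n-B$ are at most $t_0^{1/2}\Lambda_n$. On $[t_0,1]$ these processes are Lipschitz, uniformly in $n$. So along the subsequence the laws of $(W,B,X^n,Y^n)$ are tight for the uniform topology. Let $(W,B,X,Y)$ be a limit in law.

The joint law of $(W,B)$ is unchanged. The increments of $W$ after time $t$ are independent of the path of $(W,B,X,Y)$ up to time $t$, since this property is preserved by weak limits. Hence $W$ is a Brownian motion for the augmented filtration of the quadruple.

For each $t_0>0$, $b$ is bounded and continuous in space on $[t_0,1]$, so $X$ and $Y$ solve the equation on $[t_0,1]$. By \eqref{tmp.fixed} and monotone convergence in $t_0$, the integral $\int_0^1(|b(t,X_t)|+|b(t,Y_t)|)\,dt$ has finite mean. Also $X_0=Y_0=0$. Letting $t_0\downarrow0$, we conclude that $X$ and $Y$ are solutions in the sense of Definition \ref{def.sol}. Finally, \eqref{tmp.fixed} and the portmanteau theorem give $\PP(|X_T-Y_T|\ge\varrho)\ge1/2$.
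\end{proof}

Theorem \ref{thm.lps}(a), Proposition \ref{prop.super} and Theorem \ref{thm.counter} combine as follows.

\begin{corollary}\label{cor.iff}
Let $H\in(0,1/2)$, $d\ge2$ and $p,q\in[1,\infty)$, with $Hd(1/p-1/2)\ne1/2-H$. Strong existence and pathwise uniqueness hold for \eqref{eq.sde}, for all $b\in\LL^q_p$ and all $x\in\Rd$, if and only if both \eqref{con.lps} and \eqref{con.second} hold.
\end{corollary}

\appendix
\section{Auxiliary results}
The first lemma is a dyadic version of the usual estimate for linear Young equations. We need a bound which grows only linearly in the truncated sum $Q$, so we give a proof.

\begin{lemma}\label{lem.linear}
Let $M$ be a Lipschitz matrix valued path on $I=[a,c]$, and let $L_{a,c}$ be given by \eqref{def.L}. Let $\cD_n$ be the partition of $I$ into $2^n$ equal intervals. For $\alpha\in(0,1/2)$ put
\[
Q=\sum_{n\ge0}2^{2\alpha n}\sum_{J\in\cD_n}\big(|M_J|^2\wedge1\big).
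\]
Then $L_{a,c}\le C_\alpha(Q^{1/2}+Q)$.
\end{lemma}
\begin{proof}
The case $Q=0$ is trivial. Suppose first that $0<Q\le c_\alpha$, where $c_\alpha\le1/16$ is chosen below. Then the truncation in $Q$ is inactive. For $J=[u,v]$ write $\Phi_J=\Phi_{u,v}$ and $R_J=\Phi_J-\mathrm{Id}-M_J$, and put
\[
y_n=\Big(\sum_{J\in\cD_n}|\Phi_J-\mathrm{Id}|^2\Big)^{1/2}.
\]
Since $M$ is Lipschitz, $y_n=O(2^{-n/2})$ and $\sum_{J\in\cD_n}|R_J|\to0$. If $J_1,J_2$ are the left and right halves of $J$, then
\[
R_J=R_{J_1}+R_{J_2}+(\Phi_{J_2}-\mathrm{Id})(\Phi_{J_1}-\mathrm{Id}).
\]
Iterating gives $\sum_{J\in\cD_n}|R_J|\le\frac12\sum_{l>n}y_l^2$. Consequently
\[
y_n\le2^{-\alpha n}Q^{1/2}+\frac12\sum_{l>n}y_l^2.
\]
The bound $y_n\le2^{1-\alpha n}Q^{1/2}$ holds for all large $n$, because $\alpha<1/2$. If $c_\alpha$ is small enough, downward induction extends it to all $n$. In particular $y_n\le1/2$, so $\log|\Phi_J^{\pm1}|\le2y_n$ for $J\in\cD_n$. An interval with dyadic endpoints can be partitioned into dyadic intervals, with at most two from each generation. By continuity, $L_{a,c}\le4\sum_ny_n\le C_\alpha Q^{1/2}$.

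Now let $Q>c_\alpha$. For a dyadic interval $I'\subset I$ let
\[
Q(I')=\sum_{J\subset I'}\big(|I'|/|J|\big)^{2\alpha}\big(|M_J|^2\wedge1\big),
\]
where $J$ runs over dyadic intervals. Call $I'$ bad if $Q(I')>c_\alpha$. Exchanging sums gives $\sum_{I'}Q(I')\le C_\alpha Q$, so the number $N$ of bad intervals satisfies $1\le N\le C_\alpha Q/c_\alpha$. The parent of a bad interval is bad. Hence the intervals which are not bad but have a bad parent form a partition of $I$ into $N+1$ pieces. We apply the first case on each piece and use the subadditivity of $L$.
\end{proof}

\begin{lemma}[Kolmogorov--Rogozin inequality, see \cite{Es}]\label{lem.rogozin}
For a real random variable $\zeta$, let $\mathcal Q(\zeta,\lambda)=\sup_{z\in\R}\PP(z\le\zeta\le z+\lambda)$. There is an absolute constant $C$ such that for all independent $\zeta_1,\dots,\zeta_n$ and all $0<\ell\le\lambda$,
\[
\mathcal Q\Big(\sum_{j=1}^n\zeta_j,\lambda\Big)\le\frac{C\lambda}\ell\Big(\sum_{j=1}^n\big(1-\mathcal Q(\zeta_j,\ell)\big)\Big)^{-1/2}.
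\]
\end{lemma}

\end{document}
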